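\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\hdim}{hdim}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\tM{\widetilde M}
\def\eps{\varepsilon}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\NP{Nguy$\tilde{\hat{\mathrm{e}}}$n Phan}

\title{Thin parts of nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a complete $n$-manifold with sectional curvature $-1\leq K\leq0$. We prove that, for small $\eps$, the inclusion of the $\eps$-thin part of the universal cover into the $C_n\eps$-thin part factors up to homotopy through a complex of dimension $\lfloor n/2\rfloor-1$. This dimension is optimal for every $n\geq2$. Nothing is assumed about the volume, the topological type or the closed geodesics of $M$. If $M$ is tame and has finite volume, it follows that the $\pi_1M$-cover of its boundary is a homotopy retract of such a complex, and is homotopy equivalent to one when $n\neq6,7$. For every $M$ of finite volume, tame or not, we get $H^k(\pi_1M;\Z\pi_1M)=0$ for $k<n/2$. In particular $\pi_1M$ is freely indecomposable when $n\geq3$. These results strengthen theorems of Avramidi and of Avramidi--\NP, and answer several questions of Avramidi.
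\end{abstract}
\maketitle

\section*{Introduction}
Throughout, $M$ is a complete, connected Riemannian manifold of dimension $n\geq2$ with $-1\leq K\leq0$, and $\Gamma=\pi_1M$. Gromov \cite{gromov} showed that finite volume and negative curvature force $M$ to be {\it tame}, that is, the interior of a compact manifold with boundary $\partial M$. He also showed that this fails once zero curvature is allowed. For tame $M$ we write $\partial\tM$ for the $\Gamma$-cover of the boundary. In general, its role is played by the {\it thin parts}
$$
\tM_{<\eps}:=\{x\in\tM\mid d(x,\gamma x)<\eps\mbox{ for some }\gamma\in\Gamma\setminus\{1\}\}.
$$
\begin{question}
Up to homotopy, how large can the dimension of the thin part be?
\end{question}
For tame $M$ of finite volume and $n\geq3$, Avramidi \cite{avramidi} proved that $\partial\tM$ and the universal cover $\widetilde{\partial M}$ have no homology in degrees $\geq n-2$. The strongest result we know of reaches half the dimension, under an additional geometric hypothesis.

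\begin{theorem}[Avramidi--\NP\ \cite{half}]\label{known}
Suppose $M$ has finite volume and does not have arbitrarily short closed geodesics (so that it is tame). Then every map from a finite polyhedron to $\partial\tM$ factors up to homotopy through a polyhedron of dimension $\leq\lfloor n/2\rfloor-1$.
\end{theorem}

Our main result removes both hypotheses. It also compresses the entire thin part at once, and not just one finite polyhedron at a time.

\begin{theorem}\label{main}
For every $n\geq2$ there are constants $\eps_n>0$ and $C_n>1$ with the following property. If $M$ is any complete $n$-manifold with $-1\leq K\leq0$ and $0<\eps\leq\eps_n$, then the inclusion
$$
\tM_{<\eps}\hookrightarrow\tM_{<C_n\eps}
$$
factors up to homotopy through a CW complex of dimension $\leq\lfloor n/2\rfloor-1$.
\end{theorem}

In the setting of \cite{avramidi} this gives the following.

\begin{theorem}\label{tame}
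Suppose $M$ is tame and has finite volume. Then $\partial\tM$ is a homotopy retract of a complex of dimension $\leq\lfloor n/2\rfloor-1$. Thus, for every local coefficient system $V$,
\begin{equation}\label{vanishing}
H_k(\partial\tM;V)=0,\quad H^k(\partial\tM;V)=0,\quad H_k(\widetilde{\partial M})=0\qquad\mbox{for }k\geq\lfloor n/2\rfloor.
\end{equation}
Moreover, $\partial\tM$ is homotopy equivalent to a complex of dimension $\leq\lfloor n/2\rfloor-1$ if $n\neq6,7$, and to one of dimension $\leq3$ if $n=6,7$.
\end{theorem}

\begin{remark}
Information about finite polyhedra does not by itself give the cohomology vanishing or the homotopy type. For instance, every map from a finite polyhedron to $K(\mathbb Q,1)$ factors up to homotopy through a circle, but $H^2(K(\mathbb Q,1);\Z)\neq0$.
\end{remark}

\begin{example}
Let $M$ be a product of $m=\lfloor n/2\rfloor$ finite area hyperbolic punctured tori, with an extra circle factor if $n$ is odd. Then $\partial\tM$ is homotopy equivalent to the join of $m$ infinite discrete sets, which is a nontrivial wedge of $(m-1)$-spheres. So $\lfloor n/2\rfloor-1$ cannot be lowered in either theorem. Examples with reduced homology in every degree $0,\dots,m-1$ are built in \cite{examples}.
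\end{example}

\subsection*{Applications}
The last section of \cite{avramidi} asks whether $\partial\tM$ has the homotopy type of an $(n-3)$-complex and whether $H^{n-2}(\partial\tM;V)$ always vanishes. Theorem \ref{tame} answers both questions positively for all $n\geq3$. The same section asks whether, in dimension three, loops in the $\eps$-thin part bound in the $C_3\eps$-thin part for a universal $C_3$. This is the case $n=3$ of Theorem \ref{main}. In the next two dimensions $\partial\tM$ is homotopy equivalent to a graph, which means the following.

\begin{corollary}\label{free}
If $M$ is tame, has finite volume, and $n=4$ or $5$, then each component $B$ of $\partial M$ is aspherical and the kernel of $\pi_1B\to\pi_1M$ is a free group.
\end{corollary}

Asphericity and {\it local} freeness were known for $n=4$ (see \cite{avramidi}, where the former is credited to \NP) and for $n=5$ under the hypotheses of Theorem \ref{known} \cite{half}. The next corollary applies to manifolds of infinite topological type. Its last assertion answers the final question of \cite{avramidi}.

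\begin{corollary}\label{group}
If $M$ has finite volume, then $H^k(\Gamma;F)=0$ for every free $\Z\Gamma$-module $F$ and every $k<n/2$. Hence $\Gamma$ has cohomological dimension $\geq n/2$, and it is freely indecomposable if $n\geq3$.
\end{corollary}

\subsection*{Methods}
The papers \cite{avramidi,half} study the thin part from points at infinity. We work at unit scale instead. To each thin point we attach a chain of virtually nilpotent subgroups of $\Gamma$, and so map the thin part to a complex $\cK$ of such chains. Convexity provides a map back. It remains to make the chains short, and we do this by general position. As in \cite{half}, the number $n/2$ comes from balancing the size of a nilpotent group against the number of dimensions transverse to it.

\subsection*{An illustrative example}
This paragraph is only motivation. Imagine that the thin part of $M$ is fibred by tiny flat $k$-tori whose lattices have successive minima $\lambda_1\leq\dots\leq\lambda_k$, and put $\lambda_{k+1}=1$. Wherever the gap $\lambda_{i+1}/\lambda_i$ is large, the subgroup generated by the vectors below the gap is locally constant. Label each point by the subgroups at its widest gaps. A point with $j$ labels has $j\leq k$, and it satisfies $j-1$ equations on a base of dimension $n-k$. If it also lies over a given hypersurface of the base, then generically $j\leq n-k$. So $j\leq n/2$ over that hypersurface.

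\subsection*{The general argument}
There are two difficulties. First, an isometry with small displacement may have a large rotational part, so ranks of groups do not count the collapsed directions correctly. We use a norm that sees rotation, and we count the well separated scales at which new group elements appear. Second, the thin part has to be moved to the hypersurface. A flow does this wherever there is a small parabolic element. What is left is controlled by a union of minsets, whose homotopy dimension we bound by a separate argument.

\subsection*{Related techniques}
Norms that see rotation, and the selection of shortest new generators, come from Gromov's work on almost flat manifolds \cite{bk}. Proposition \ref{limit} is an elementary instance of the local structure of collapse \cite{cfg}. The perturbation by colors in Proposition \ref{generic} follows the pattern of \cite{donaldson}. Flows along which displacements are monotone, and passing to powers with stable minsets, go back to \cite{gromov,bgs}. Small central elements and reduced nerves are used in \cite{avramidi}, and arrangements of minsets are studied in \cite{avramidi,ccr}. Our sweep of such an arrangement is modeled on Wegner's argument for convex sets in Euclidean space \cite{wegner}.

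\subsection*{Contents}
Sections \ref{geometry} and \ref{topology} collect the geometric and topological tools. Section \ref{collapsed} proves the general position statement and section \ref{minsets} deals with minsets. These two sections are independent of each other, and are combined in section \ref{proof} to prove Theorem \ref{main}. Section \ref{ends} deduces the results on finite volume manifolds. Section \ref{questions} records what is left open.

\section{Nonpositively curved geometry}\label{geometry}
We put $m=\lfloor n/2\rfloor$. Recall that $\Gamma$ is torsionfree.

\subsection{Convex sets and minsets}
Let $X\subset\tM$ be nonempty, closed and convex. Then $X$ is a topological manifold with boundary, and its tangent cone
$$
T_pX=\{v\in T_p\tM\mid d(\exp_p(tv),X)=o(t)\mbox{ as }t\downarrow0\}
$$
at any $p\in X$ is a convex cone spanning a subspace of dimension $\dim X$ (see \cite[\S1]{cg}).

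For an isometry $\gamma$ of $X$, let $d_\gamma(x)=d(x,\gamma x)$ and $|\gamma|=\inf d_\gamma$, and let $\Min(\gamma)$ be the set where the infimum is attained. If this set is empty then $\gamma$ is {\it parabolic}. Otherwise $\gamma$ is {\it semisimple}, and it is {\it elliptic} or {\it hyperbolic} according as $|\gamma|=0$ or $|\gamma|>0$. We use the following facts from \cite[II.2, II.6]{bh}.
\begin{itemize}
\item[(F1)] The function $d_\gamma$ is convex. The closest point projection to a $\gamma$-invariant closed convex set is $1$-Lipschitz and does not increase $d_\gamma$.
\item[(F2)] Let $k\geq1$. If $\gamma$ is parabolic, so is $\gamma^k$. If $\gamma$ is semisimple, then $|\gamma^k|=k|\gamma|$ and $\Min(\gamma)\subset\Min(\gamma^k)$.
\item[(F3)] If $\gamma$ is hyperbolic, then $\Min(\gamma)=X'\times\R$ is the union of its axes. An isometry commuting with $\gamma$ acts on it as the product of an isometry of $X'$ and a translation. The union of all lines in $X$ parallel to the axes is a closed convex set $X''\times\R$, on which $\gamma$ is the product of an isometry $\gamma''$ and a translation, and $X'=\Fix(\gamma'')$.
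\item[(F4)] The minsets of finitely many commuting semisimple isometries meet in a nonempty set $X'\times\R^r$. The isometries act trivially on $X'$, and on $\R^r$ by translations that span it. (Iterate (F1) and (F3).)
\end{itemize}

\begin{lemma}\label{dimension}
Let $\gamma$ be an isometry of $X$.
\begin{enumerate}
\item[(a)] Suppose $\gamma$ is hyperbolic and $\Pi\supset\Min(\gamma)$ is a closed convex union of lines in $X$ parallel to its axes. If $\dim\Pi=\dim\Min(\gamma)$, then $\Pi=\Min(\gamma)$.
\item[(b)] If $\gamma$ is elliptic and $\dim\Min(\gamma)\geq\dim X-1$, then $\gamma^2=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $\Pi=\Pi'\times\R$. The isometry $\gamma''$ fixes a nonempty open subset of $\Pi'$. Since geodesics do not branch, it fixes all of $\Pi'$.

(b) At a fixed point $p$, the isometry $\gamma$ induces an orthogonal transformation of the span of $T_pX$, and is determined by it. This transformation fixes a subspace of codimension $\leq1$.
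\end{proof}

\subsection{Nilpotent groups and their thin parts}
After rescaling, the Margulis lemma \cite{bgs} says that there are $\kappa\in(0,1]$ and $I\in\mathbb N$, depending only on $n$, such that if $-\kappa\leq K\leq0$ then each group
$$
\Gamma_x:=\left<\gamma\in\Gamma\mid d_\gamma(x)<10\right>
$$
has a normal nilpotent subgroup of index $\leq I$. {\it We assume $-\kappa\leq K\leq0$ until the rescaling at the end of section \ref{proof}.}

Put $J=I!$ and $G^J=\left<g^J\mid g\in G\right>$. For every subgroup $G$ of $\Gamma_x$, the group $G^J$ is finitely generated and nilpotent. A finitely generated nilpotent group $N<\Gamma$ is torsionfree of cohomological dimension $\leq n$, so its nilpotency class is $\leq n$. We also need two facts about such $N$ from \cite[\S7]{bgs}.
\begin{itemize}
\item[(F5)] The semisimple elements of $N$ are central in $N$.
\item[(F6)] If $a,b\in N$ and $z=[a,b]\neq1$ is central in $N$, then $|z|=0$. In particular $z$ is parabolic.
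\end{itemize}

\begin{lemma}\label{contractible}
For every subgroup $G$ of $\Gamma_x$, the set
$$
T(G):=\bigcup_{1\neq\gamma\in G^J}\{d_\gamma<1\}\subset\tM_{<1}
$$
is empty or contractible.
\end{lemma}
\begin{proof}
If $T(G)\neq\emptyset$, then $G^J$ has a central element $z\neq1$ with $|z|<1$. This is clear if $G^J$ is abelian and follows from (F6) otherwise. For $|z|<t<1$, the convex set $\{d_z\leq t\}\subset T(G)$ is $G^J$-invariant. By (F1), the geodesic deformation retraction onto it preserves $\{d_\gamma<1\}$ for each $\gamma\in G^J$.
\end{proof}

\subsection{A norm that sees rotation}
For $g\in\Gamma$ and $x\in\tM$ define
$$
\|g\|_x:=\sup_{y\in\tM}e^{-d(x,y)}d_g(y).
$$
This is finite because $d_g$ is $2$-Lipschitz. Directly from the definition,
\begin{equation}\label{norm}
\begin{gathered}
d_g(x)\leq\|g\|_x=\|g^{-1}\|_x,\qquad\|gh\|_x\leq\|g\|_x+\|h\|_x,\\
\|g\|_y\leq e^{d(x,y)}\|g\|_x,\qquad\|hgh^{-1}\|_{hx}=\|g\|_x.
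\end{gathered}
\end{equation}
Only finitely many elements of $\Gamma$ have norm at $x$ below a given bound.

\begin{lemma}\label{ball}
If $d_g\leq\delta$ on the closed unit ball about $x$, then $\|g\|_x\leq4\delta$.
\end{lemma}
\begin{proof}
Let $c$ be a unit speed geodesic with $c(0)=x$. Join $c$ to $gc$ through geodesics $c_s$, $s\in[0,1]$, such that $c_s(0)$ and $c_s(1)$ move along geodesic segments at constant speed. By convexity each $c_s$ has speed $\leq1$, so the Jacobi field $W=\partial_sc_s$ satisfies $|W''|\leq|W|$. Since $|W|$ is convex, $|W|\leq\delta$ on $[0,1]$. Taylor's formula gives $|W'(0)|\leq3\delta$, and so $|W(r)|\leq\delta\cosh r+3\delta\sinh r\leq4\delta e^r$ for $r\geq0$. Integrating in $s$ gives $d_g(c(r))\leq4\delta e^r$.
\end{proof}

\begin{lemma}[Small powers]\label{powers}
For every $t>0$ there is $\eps=\eps(n,t)>0$ such that $d_\gamma(x)<\eps$ implies $\|\gamma^j\|_x<t$ for some $j\geq1$.
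\end{lemma}
\begin{proof}
By volume comparison, the closed balls of radii $1$ and $2$ about $x$ have $(t/20)$-nets whose sizes are bounded in terms of $n$ and $t$. Let $Q=Q(n,t)$ bound the number of maps from the first net to the second, and take $\eps=1/Q$. Each of $1,\gamma,\dots,\gamma^Q$ maps the first ball into the second, so two of them differ by at most $t/10$ on the first net. They then differ by at most $t/5$ on the unit ball, and Lemma \ref{ball} applies.
\end{proof}

Small elements can be linearized as follows. Fix $x$ and write $\|g\|=\|g\|_x$. Let $\ell(g)$ be the function
$$
\ell(g)(p,q):=d(p,gq)^2-d(p,q)^2,\qquad p,q\in\overline B(x,2),
$$
and let $|\cdot|$ be the sup norm on such functions. Put $A=120$.

\begin{lemma}\label{linear}
We have $|\ell(g)|\geq\|g\|/2$, and $|\ell(g)|\leq A\|g\|$ if $\|g\|\leq1$. Moreover, for integers $a_j$,
$$
\Big|\ell(g_1^{a_1}\cdots g_k^{a_k})-\sum a_j\ell(g_j)\Big|\leq A\Big(\sum|a_j|\,\|g_j\|\Big)^2.
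$$
\end{lemma}
\begin{proof}
Given $q\in\overline B(x,1)$, choose $p$ at distance $1$ from $q$ so that $q$ lies on the segment $[p,gq]$. Then $\ell(g)(p,q)\geq2d_g(q)$, and Lemma \ref{ball} gives the lower bound. The upper bound follows from $|\ell(g)(p,q)|\leq d_g(q)(8+d_g(q))$ and $d_g(q)\leq e^2\|g\|$.

The gradient of $d(\cdot,q')^2-d(\cdot,q)^2$ at $y$ is $2(\exp_y^{-1}q-\exp_y^{-1}q')$, which has length $\leq2d(q,q')$. Hence
$$
|d(p',q')^2-d(p',q)^2-d(p,q')^2+d(p,q)^2|\leq2d(p,p')d(q,q').
$$
Taking $p'=g^{-1}p$ and $q'=hq$ gives $|\ell(gh)-\ell(g)-\ell(h)|\leq2e^4\|g\|\|h\|\leq A\|g\|\|h\|$. In particular $|\ell(g^{-1})+\ell(g)|\leq A\|g\|^2$. Applying these two estimates one letter at a time proves the last assertion.
\end{proof}

\subsection{Invariant convex functions from small parabolic elements}
\begin{lemma}\label{central}
There is $t_1=t_1(n)>0$ with the following property. If $\|\gamma\|_x<t_1$ for some parabolic $\gamma\in\Gamma$, then there is a finite nonempty set $Z_x\subset\Gamma_x$ of parabolic elements, each moving $x$ by less than $1$, such that
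$$
\phi_x:=\sum_{z\in Z_x}d_z
$$
is a smooth, convex, $\Gamma_x$-invariant function on $\tM$ with no minimum.
\end{lemma}
\begin{proof}
Take $t_1=J^{-1}(2e^{20I})^{-n}$. Let $N$ be a normal nilpotent subgroup of $\Gamma_x$ of index $\leq I$. It has coset representatives and generators of length $<2I$ in the defining generators of $\Gamma_x$. These move $x$ by less than $20I$, so by (\ref{norm}) conjugation by one of them multiplies $\|\cdot\|_x$ by at most $e^{20I}$.

Start with $z=\gamma^J\in N$. As long as $z$ is not central in $N$, replace it by a nontrivial commutator with a generator. After fewer than $n$ steps we reach a central element, which is parabolic by (F2) or (F6). Let $Z_x$ be its conjugacy class in $\Gamma_x$. This is a finite subset of the center of $N$, and its elements have norm $<1$ at $x$.

The function $\phi_x$ is convex and invariant, and it is smooth because the $z$ have no fixed points. Given $y$, pick $z\in Z_x$ and $|z|<t<d_z(y)$. Projecting $y$ to the $Z_x$-invariant set $\{d_z\leq t\}$ decreases $d_z$ and increases no other summand. So $y$ is not a minimum.
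\end{proof}

\section{Algebraic topology}\label{topology}
We use three standard tools, all found in \cite[\S10]{bjorner}.
\begin{itemize}
\item (Carriers) Assign to each simplex $\tau$ of a simplicial complex a contractible subspace $T_\tau$ of some space, with $T_{\tau'}\subset T_\tau$ for $\tau'\subset\tau$. A map is {\it carried} if it sends each $\tau$ into $T_\tau$. A carried map on a subcomplex extends to a carried map on the whole complex, and any two carried maps are homotopic.
\item (Nerves) A finite union of convex polytopes is homotopy equivalent to its nerve.
\item (Closures) If $\sigma\mapsto\overline\sigma\geq\sigma$ is an order preserving self-map of a poset, then the order complexes of the poset and of the image are homotopy equivalent.
\end{itemize}
For $k\geq0$, we write $\hdim L\leq k$ if $L$ is homotopy equivalent to a CW complex of dimension $\leq k$. It is convenient to let $\hdim L\leq-1$ mean that $L$ is {\it empty or contractible}.

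\begin{lemma}\label{attach}
Let $k\geq0$ and let a complex $\cN$ be the union of subcomplexes $\cN_0\subset\cN_1\subset\cdots$ with $\hdim\cN_0\leq k$. Suppose each $\cN_i$, $i\geq1$, is the union of $\cN_{i-1}$ and a contractible subcomplex which meets $\cN_{i-1}$ in $L_i$, where $\hdim L_i\leq k-1$. Then $\hdim\cN\leq k$.
\end{lemma}
\begin{proof}
Up to homotopy, $\cN_i$ is the mapping cone of $L_i\to\cN_{i-1}$. So each step either changes nothing or attaches cells of dimension $\leq k$. We get complexes $Q_0\subset Q_1\subset\cdots$ of dimension $\leq k$ with compatible homotopy equivalences $Q_i\to\cN_i$. Their union is a homotopy equivalence by Whitehead's theorem.
\end{proof}

\begin{lemma}\label{euclidean}
The nerve $L$ of finitely many convex subsets of $\R^k$ has $\hdim L\leq k-1$.
\end{lemma}
\begin{proof}
This is clear for $k=0$. Otherwise, choose a point in each nonempty intersection and replace each set by the convex hull of the chosen points in it. The nerve is unchanged. It is homotopy equivalent to the union, which is a compact polyhedron in $\R^k$. The $k$-simplices of such a polyhedron can be collapsed one at a time through free faces.
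\end{proof}

\section{Collapsed points}\label{collapsed}
Call $g\in\Gamma\setminus\{1\}$ {\it irreducible at $x$} if it is not in the subgroup generated by the elements of smaller norm at $x$. Put $\Lambda=8(n+1)A$. A point $x$ is {\it $(k,\eta)$-collapsed} if there are elements $g_1,\dots,g_k$, irreducible at $x$, with
\begin{equation}\label{separated}
\Lambda\|g_j\|_x\leq\|g_{j+1}\|_x\quad(1\leq j<k),\qquad\|g_k\|_x\leq\eta.
\end{equation}
These elements may generate a group of rank less than $k$. Nevertheless, we will see that near such a point a $\Gamma$-invariant function essentially depends on at most $n-k$ variables.

\subsection{Independence of irreducible elements}
\begin{lemma}\label{independent}
There is $c=c(n)>0$ such that if $k\leq n+1$ and the irreducible elements $g_1,\dots,g_k$ satisfy (\ref{separated}) with $\eta\leq c$, then
$$
\|g_1^{a_1}\cdots g_k^{a_k}\|_x\geq c\,\omega\qquad\mbox{whenever}\qquad\omega:=\sum|a_j|\,\|g_j\|_x\leq c.
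$$
\end{lemma}
\begin{proof}
Let $e_j=\ell(g_j)/\|g_j\|$, so that $1/2\leq|e_j|\leq A$. We show by induction on $k$ that, for small enough $\eta$,
\begin{equation}\label{frame}
\Big|\sum_{j\leq k}s_je_j\Big|\geq c_k\sum_{j\leq k}|s_j|\qquad\mbox{for all }s\in\R^k,
\end{equation}
where $c_k>0$ depends only on $k$. We can take $c_1=1/2$. For the inductive step it is enough to show that $e_k$ has distance $\geq1/8$ from the span of $e_1,\dots,e_{k-1}$.

Suppose that $|e_k+\sum_{j<k}s_je_j|<1/8$. Then $\sum_{j<k}|s_j|\leq S:=(A+1)/c_{k-1}$. Round $s_j\|g_k\|/\|g_j\|$ toward zero to get an integer $a_j$, and let $w=g_1^{a_1}\cdots g_{k-1}^{a_{k-1}}g_k$. By Lemma \ref{linear} and (\ref{separated}),
$$
|\ell(w)|\leq\Big(\frac18+\frac{nA}{\Lambda}+A(S+1)^2\eta\Big)\|g_k\|<\frac12\|g_k\|
$$
once $\eta$ is small. So $\|w\|<\|g_k\|$. This contradicts the irreducibility of $g_k$ and proves (\ref{frame}).

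Finally, for $\omega\leq1$, Lemma \ref{linear} and (\ref{frame}) give $A\|g_1^{a_1}\cdots g_k^{a_k}\|\geq c_k\omega-A\omega^2$ for all integers $a_j$. The lemma follows.
\end{proof}

\subsection{Euclidean limits}
Consider a sequence of $n$-manifolds $M_i=\tM_i/\Gamma_i$ with $-\eta_i\leq K\leq0$ and $\eta_i\to0$, and points $x_i\in\tM_i$. Identify $\tM_i$ with $\R^n$ by the exponential map at $x_i$. By Rauch comparison, the metrics converge locally uniformly to the Euclidean one.

\begin{proposition}\label{limit}
Suppose each $x_i$ is $(k,\eta_i)$-collapsed, where $k\leq n+1$. After passing to a subsequence, there are a $k$-dimensional subspace $V\subset\R^n$ and a smooth surjection $\Theta:\R^n\to\R^n$, nonsingular outside a null set, with the following property. If $u$ is a locally uniform limit of continuous $\Gamma_i$-invariant functions, then $u\circ\Theta$ is invariant under translation by $V$. In particular $k\leq n$.
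\end{proposition}
\begin{proof}
A sequence of elements $h_i\in\Gamma_i$ of bounded norm subconverges to a Euclidean isometry. The norms converge too, because distant points contribute uniformly little to them. Let $g_{i1},\dots,g_{ik}$ be as in (\ref{separated}) and define
$$
\varphi_j(s)=\lim_{i\to\infty}g_{ij}^{\,J\lfloor s/(J\|g_{ij}\|)\rfloor}.
$$
Along a subsequence these limits exist for all rational $s$. Subadditivity of the norm then shows that they exist for all $s$, and that $\varphi_j$ is a one-parameter group with $\|\varphi_j(s)\|\leq|s|$. By Lemma \ref{independent}, $\|\varphi_1(s_1)\cdots\varphi_k(s_k)\|\geq c\sum|s_j|$ for small $s$. So the Killing fields generating the $\varphi_j$ are linearly independent. The $\varphi_j$ are limits of elements of the groups $(\Gamma_i)_{x_i}^J$, which are nilpotent of class $\leq n$. Hence the closure of the group they generate is a connected nilpotent Lie group. Let $\mathfrak n$ be its Lie algebra.

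We check that $\mathfrak n$ is abelian. Write its elements as vector fields $y\mapsto Sy+v$ with $S$ skew. The linear parts form a nilpotent subalgebra of $\mathfrak{so}(n)$, so they commute. Up to sign, the bracket of two elements is therefore the constant field $w=Sv'-S'v$. By nilpotence, powers of $S$ and $S'$ kill $w$, and so $Sw=S'w=0$. Thus $w$ is orthogonal to the images of $S$ and $S'$, which forces $w=0$.

Split $\R^n=\mathbb C^p\oplus\R^{n-2p}$, where the second summand is the common kernel of the linear parts and they act diagonally on the first. A generic element $Sy+v$ of $\mathfrak n$ has $S$ invertible on $\mathbb C^p$. Move the origin so that $v\in\R^{n-2p}$. For any other element, $Sv'=S'v=0$ gives $v'\in\R^{n-2p}$. So, in the polar coordinates
$$
\Theta(r,\theta,y)=(r_1e^{\sqrt{-1}\theta_1},\dots,r_pe^{\sqrt{-1}\theta_p},y),\qquad(r,\theta,y)\in\R^p\times\R^p\times\R^{n-2p},
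$$
the $\varphi_j$ lift to $k$ independent translation flows. Let $V$ be their span. A limit of invariant functions is invariant under the $\varphi_j$, and the proposition follows.
\end{proof}

\begin{corollary}\label{atmostn}
There is $\eta_0=\eta_0(n)>0$ such that if $-\eta_0\leq K\leq0$, then no point of $\tM$ is $(n+1,\eta_0)$-collapsed.\qed
\end{corollary}

\subsection{General position}
Give $\R^{n+1}$ the sup norm. Let $\Delta\subset\R^{n+1}$ be the set of vectors with at least $m+1$ equal coordinates. It is a finite union of subspaces of codimension $m$. Put $b=\log\Lambda+2$. Given a $\Gamma$-invariant set $P\subset\tM$, let $D=d(\cdot,P)$, with $D=\infty$ if $P$ is empty, and let
$$
\Sigma(\eta):=\{x\in\tM\mid x\mbox{ is $(m+1,\eta)$-collapsed and }|D(x)-1|\leq\eta\}.
$$
This set is $\Gamma$-invariant and shrinks as $\eta$ decreases. The constants below do not depend on $M$ or $P$.

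\begin{lemma}[Local general position]\label{local}
For every $\delta>0$ there is $\eta=\eta(n,\delta)>0$ with the following property. Suppose $-\eta\leq K\leq0$, and let $u:\tM\to\R^{n+1}$ be $\Gamma$-invariant and $2$-Lipschitz with $|u|\leq b+1$. Then for every unit ball $B\subset\tM$ there is $w\in\R^{n+1}$ with $|w|<\delta$ such that $u+w$ has distance $\geq\eta$ from $\Delta$ on $B\cap\Sigma(\eta)$.
\end{lemma}
\begin{proof}
Suppose there are counterexamples $(M_i,P_i,u_i,B_i)$ with $\eta_i\to0$. The sets $B_i\cap\Sigma(\eta_i)$ are nonempty, and we take base points $x_i$ in them. Pass to a subsequence such that Proposition \ref{limit} holds with $k=m+1$, and $u_i\to u$ and $D_i\to D$ locally uniformly. The limit $u$ is Lipschitz and $D$ is $1$-Lipschitz.

Let $E=\{D=1\}$. Each point of $E$ is at distance $1$ from a zero of $D$, so it lies on the boundary of an open unit ball that misses $E$. Thus $E$ has no density points and is a null set. Then $\Theta^{-1}(E)$ is null and $V$-invariant, so $E'=\Theta^{-1}(E)\cap V^\perp$ is null in $V^\perp$. Since
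$$
\dim V^\perp=n-m-1\leq m,
$$
the set $E'$ has $m$-dimensional Hausdorff measure zero. So does its locally Lipschitz image $u(\Theta(E'))=u(E)$. As $\Delta$ has codimension $m$, the set $u(E)+w$ misses $\Delta$ for almost every $w$. Fix such a $w$ with $|w|<\delta$.

The sets $B_i\cap\Sigma(\eta_i)$ lie in a fixed ball and accumulate only on $E$. So, for large $i$, the distance from $u_i+w$ to $\Delta$ on these sets is bounded below by a positive constant. This is a contradiction.
\end{proof}

\begin{proposition}[General position]\label{generic}
There is $\eta_*=\eta_*(n)>0$ with the following property. Suppose $-\eta_*\leq K\leq0$, and let $u:\tM\to[0,b]^{n+1}$ be $\Gamma$-invariant and $1$-Lipschitz. Then there is a continuous map $u':\tM\to\R^{n+1}$ with $|u'-u|<1$ and $u'(\Sigma(\eta_*))\cap\Delta=\emptyset$.
\end{proposition}
\begin{proof}
We regard invariant functions and sets as living on $M$. Choose a maximal $1$-separated subset of $M$. By Bishop--Gromov volume comparison, it can be colored with $Q=Q(n)$ colors so that distinct points of the same color are more than $4$ apart. For each of its points $p$, let $\chi_p:M\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B(p,1)$ and zero outside $B(p,2)$. Define
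$$
\delta_1=1/2,\qquad\eta_i=\eta(n,\delta_i),\qquad\delta_{i+1}=\min(\delta_i,\eta_i)/4,\qquad\eta_*=\min_{1\leq i\leq Q}\eta_i.
$$
We treat the colors in turn. At step $i$, apply Lemma \ref{local} to the current function and a lift of $B(p,1)$, for each $p$ of color $i$. This gives vectors $w_p$ with $|w_p|<\delta_i$, and we add $\sum\chi_pw_p$ to the function. The supports are disjoint, so the values and the Lipschitz constant change by at most $\delta_i$. Since $\sum\delta_i\leq2/3$, the lemma applies at every step.

After step $i$, the function has distance $\geq\eta_i$ from $\Delta$ on the part of $\Sigma(\eta_*)$ covered by unit balls of color $i$. The later steps change it by at most $\eta_i/3$. The unit balls cover $M$, so the final function is the required $u'$.
\end{proof}

\section{Arrangements of minsets}\label{minsets}
\begin{proposition}\label{arrangement}
Let $X\subset\tM$ be a closed convex set of dimension $q$. Let $\{\gamma_i\}$ be a family of semisimple isometries of $X$ whose minsets $X_i=\Min(\gamma_i)$ form a locally finite family. Suppose that $X_i=\Min(\gamma_i^2)$, and that $\gamma_i$ commutes with $\gamma_j$ whenever $X_i$ meets $X_j$. Then the nerve $\cN$ of $\{X_i\}$ satisfies
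$$
\hdim\cN\leq\lfloor q/2\rfloor-1.
$$
\end{proposition}
\begin{proof}
We induct on $q$. If some $X_i=X$, then $\cN$ is a cone, so assume this does not happen. By Lemma \ref{dimension}(b), every elliptic $\gamma_i$ has $\dim X_i\leq q-2$. If $q\leq1$, there are no hyperbolic $\gamma_i$ either, since an axis would be all of $X$, and so $\cN$ is empty. Now let $q\geq2$. Call $i$ {\it wide} if $\gamma_i$ is hyperbolic and $\dim X_i=q$. Write $X_\sigma=\bigcap_{i\in\sigma}X_i$.

\smallskip\noindent{\bf Case 1: All indices are wide.}
Fix $o\in X$. For a simplex $\sigma$ of $\cN$, let $p(\sigma)$ be the point of $X_\sigma$ closest to $o$. Each ball contains finitely many of these points, so we can list them as $p_1,p_2,\dots$ in order of nondecreasing distance from $o$. If $\tau\subset\sigma$, then $p(\tau)$ either equals $p(\sigma)$ or is strictly closer to $o$. So the simplices with $p(\sigma)\in\{p_1,\dots,p_k\}$ form a subcomplex $\cN_k$.

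Let $p=p_k$. Then $\cN_k$ is the union of $\cN_{k-1}$ and the simplex $\sigma_p=\{i\mid p\in X_i\}$, and $p(\sigma_p)=p$. They meet in
$$
L=\{\sigma\subset\sigma_p\mid X_\sigma\mbox{ contains a point closer to $o$ than $p$ is}\}.
$$
For $\sigma\subset\sigma_p$, let $V_\sigma\subset T_p\tM$ be the span of the directions of the axes through $p$ of the $\gamma_i$, $i\in\sigma$. Put $V=V_{\sigma_p}$ and $r=\dim V$. If $p=o$, then $L$ is empty. Otherwise we will show that
\begin{equation}\label{twobounds}
\hdim L\leq r-2\qquad\mbox{and}\qquad\hdim L\leq q-r-2.
\end{equation}
In both situations $\hdim L\leq\lfloor q/2\rfloor-2$, and Lemma \ref{attach} finishes Case 1.

For the first bound, let $\overline\sigma=\{j\in\sigma_p\mid V_{\{j\}}\subset V_\sigma\}$. If $j\in\overline\sigma$, then by (F4) the set $X_\sigma$ is a union of lines parallel to the axes of $\gamma_j$. Since $j$ is wide, Lemma \ref{dimension}(a) shows that all such lines in $X$ lie in $X_j$. Thus $X_{\overline\sigma}=X_\sigma$, and $\sigma\mapsto\overline\sigma\supset\sigma$ is an order preserving self-map of the poset of simplices of $L$. Along a chain in its image, the spaces $V_\sigma$ increase strictly. They are nonzero, and they differ from $V$ because $\sigma_p\notin L$. So such a chain has at most $r-1$ terms.

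For the second bound, let $\nu=\exp_p^{-1}(o)$. By convexity of the distance from $o$, a simplex $\sigma\subset\sigma_p$ is in $L$ exactly when $T_pX_\sigma$ contains a vector $v$ with $\left<v,\nu\right>>0$. By (F1), the projection to $X_i$ maps $X_j$ into itself for $i,j\in\sigma$. So the composition of these projections maps $X$ into $X_\sigma$. It moves any $y\in\tM$ into $X_\sigma$ by at most $\sum_{i\in\sigma}d(y,X_i)$, because each projection is $1$-Lipschitz. It follows that
$$
T_pX_\sigma=\bigcap_{i\in\sigma}T_pX_i.
$$
By (F4), the convex cones $T_pX_i$, $i\in\sigma_p$, all contain $V$, so they are invariant under translation by $V$. Also $\nu\perp V$, since $\sigma_p\notin L$. Hence $L$ is the nerve of the intersections of these cones with the affine space
$$
\{v\in\mathrm{span}(T_pX)\mid v\perp V,\ \left<v,\nu\right>=1\}\cong\R^{q-r-1}.
$$
Lemma \ref{euclidean} now gives the second bound in (\ref{twobounds}).

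\smallskip\noindent{\bf Case 2: The general case.}
Start with the full subcomplex on the wide indices, to which Case 1 applies, and add the countably many other vertices one at a time. Adding $i$ attaches a cone along the nerve $L_i$ of the nonempty sets $X_i\cap X_j$, where $j$ runs over the earlier vertices. The corresponding $\gamma_j$ act on $X_i$. By (F1), both $\gamma_j$ and $\gamma_j^2$ have minset $X_i\cap X_j$ there.

If $\gamma_i$ is elliptic, this is an arrangement of the same kind in dimension $\leq q-2$. If $\gamma_i$ is hyperbolic, then $X_i=X'\times\R$ with $\dim X'\leq q-2$, because $i$ is not wide. By (F3), the $\gamma_j$ then induce an arrangement of the same kind on $X'$ with nerve $L_i$. Either way, induction gives $\hdim L_i\leq\lfloor q/2\rfloor-2$, and Lemma \ref{attach} applies.
\end{proof}

We apply this to the set of short stable elements
$$
\cS:=\{\gamma\in\Gamma\mid\gamma\mbox{ is hyperbolic},\ |\gamma|<1,\ \Min(\gamma)=\Min(\gamma^{2J})\}.
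$$

\begin{corollary}\label{stable}
\begin{enumerate}
\item[(a)] The nerve $\cN$ of $\{\Min(\gamma)\}_{\gamma\in\cS}$ has $\hdim\cN\leq m-1$.
\item[(b)] If $\gamma\in\Gamma$ is hyperbolic and $|\gamma|<(2J)^{-n}$, then some power of $\gamma^J$ is in $\cS$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) The family is locally finite because $\Gamma$ is discrete. If two of the minsets meet at $x$, then both elements lie in $\Gamma_x$, so their $J$-th powers commute by (F5). Apply Proposition \ref{arrangement} to $X=\tM$ and the family $\{\gamma^J\}_{\gamma\in\cS}$, which has the same minsets by (F2).

(b) The minsets of $\gamma^{J(2J)^i}$, $0\leq i\leq n$, increase with $i$ and have dimensions between $1$ and $n$. So two consecutive ones have the same dimension, and they are equal by Lemma \ref{dimension}(a). The first of the two elements is in $\cS$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
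\subsection{Setup}
We choose the following constants, in order. They depend only on $n$.
\begin{itemize}
\item $\eta=\min(\kappa,\eta_0,\eta_*)$, and $s_j=\log\eta-3bj$ for $j=1,\dots,n+1$.
\item $t>0$ is smaller than $e^{s_{n+1}}$, $t_1$ and $(2J)^{-n}/3$.
\item $\eps\in(0,1)$ is at most the constant $\eps(n,e^{-2}t)$ of Lemma \ref{powers}.
\end{itemize}
Assume for now that $-\eta\leq K\leq0$. We will factor the inclusion $\tM_{<\eps}\hookrightarrow\tM_{<1}$. By Lemma \ref{powers} and (\ref{norm}),
\begin{equation}\label{near}
d(x,\{d_\gamma<\eps\})<2\quad\Longrightarrow\quad\|\gamma^j\|_x<t\mbox{ for some }j\geq1.
\end{equation}
Define
$$
Y:=\{x\mid\|\gamma\|_x<t\mbox{ for some }\gamma\neq1\},\qquad P:=\bigcup_{\gamma\ \mathrm{parabolic}}\{d_\gamma<\eps\},\qquad D:=d(\cdot,P).
$$
The set $Y$ is open, lies in $\tM_{<1}$, and contains both $\tM_{<\eps}$ and $\{D<2\}$. Finally, let
$$
\Omega:=\{|D-1|<\eta/2\}\subset Y.
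$$

\subsection{The chain of groups at a point}
Let $G_x(s)$ be the group generated by the elements with $\|\gamma\|_x<e^s$. We use two properties of these groups.
\begin{itemize}
\item $G_x(s)\subset G_y(s+d(x,y))$, by (\ref{norm}).
\item If $G_x(s)\subsetneq G_x(s')$, then an element of least norm in $\Gamma\setminus G_x(s)$ is irreducible at $x$ and has norm in $[e^s,e^{s'})$.
\end{itemize}
The width of the gap at $s_j$ is measured by
$$
u_j(x):=\sup\{a\in[0,b]\mid G_x(s_j-a)=G_x(s_j+a)\}.
$$
If $d=d(x,y)\leq a<u_j(x)$, then the inclusions
$$
G_x(s_j-a)\subset G_y(s_j-a+d)\subset G_y(s_j+a-d)\subset G_x(s_j+a)
$$
are equalities. So the $\Gamma$-invariant function $u_j$ is $1$-Lipschitz, and $G_y(s_j)=G_x(s_j)$ whenever $d(x,y)<u_j(x)$.

At every point, $\max_ju_j=b$. Otherwise each of the $n+1$ intervals $[s_j-b,s_j+b)$ would contain the logarithm of the norm of an irreducible element. These intervals are at least $b>\log\Lambda$ apart, so this would contradict Corollary \ref{atmostn}.

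Let $u'$ be the perturbation of $u=(u_1,\dots,u_{n+1})$ given by Proposition \ref{generic}. Call $j$ {\it active at $x$} if $u'_j(x)=\max_iu'_i(x)$. In that case $u_j(x)>b-2=\log\Lambda$. For $x\in Y$, put
$$
\sigma(x):=\{G_x(s_j)\mid j\mbox{ is active at }x\}.
$$
This is a nonempty chain of subgroups of $\Gamma_x$. Each of them contains all elements of norm $<t$ at $x$, and in particular is nontrivial. An index that is not active at $x$ is not active at nearby points. So there is an open ball $B_x\subset Y$ about $x$, of radius $<\eta/2$, such that
\begin{equation}\label{semicontinuous}
\sigma(y)\subset\sigma(x)\qquad\mbox{for all }y\in B_x.
\end{equation}
If $\gamma\neq1$ and $\|\gamma\|_x<t$, then $d_{\gamma^J}\leq eJt<1$ on $B_x$. Therefore
\begin{equation}\label{inside}
B_x\subset T(G)\qquad\mbox{for all }G\in\sigma(x).
\end{equation}

\begin{lemma}[Short chains]\label{short}
If $x\in Y$ and $|D(x)-1|\leq\eta$, then $\sigma(x)$ has at most $m$ elements.
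\end{lemma}
\begin{proof}
Suppose $G_0\subsetneq\dots\subsetneq G_m$ are in $\sigma(x)$, where $G_i=G_x(s_{j_i})$ and $j_i$ is active. Then $u'(x)\in\Delta$. Put $G_{-1}=1$ and let $g_i$ be an element of least norm in $\Gamma\setminus G_{i-1}$. It is irreducible and $\|g_i\|_x<e^{s_{j_i}}\leq\eta$. Since $j_i$ is active, $G_i=G_x(s_{j_i}+\log\Lambda)$, and so $\|g_{i+1}\|_x\geq\Lambda e^{s_{j_i}}>\Lambda\|g_i\|_x$ for $i<m$. Thus $x$ is $(m+1,\eta)$-collapsed and lies in $\Sigma(\eta_*)$. This contradicts the choice of $u'$.
\end{proof}

\subsection{Factoring through the complex of chains}
Consider the subgroups $G<\Gamma$ that lie in some $\Gamma_x$ and have $T(G)\neq\emptyset$. Let $\cK$ be the simplicial complex whose simplices are the finite chains of such groups. By Lemma \ref{contractible}, assigning to a chain the set $T(G)$ of its largest group $G$ defines a carrier. Let $\cK'$ be the full subcomplex on the groups with $\cS\cap G^J\neq\emptyset$.

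We construct a carried map $h:\cK\to\tM_{<1}$ whose restriction to $\cK'$ factors through the nerve $\cN$ of Corollary \ref{stable}. The elements of $\cS\cap G^J$ commute by (F5), so by (F4) they span a (possibly infinite) simplex of $\cN$. Using these simplices as a carrier, we get a map $\alpha:\cK'\to\cN$. There is also a map $\beta:\cN\to\tM_{<1}$ sending each simplex $\tau$ into the star-shaped set $\bigcup_{\gamma\in\tau}\Min(\gamma)$. For $\gamma\in\cS\cap G^J$ we have $\Min(\gamma)\subset T(G)$. So $\beta\alpha$ is carried, and we let $h$ be a carried extension of it.

Triangulate $Y$ so that every simplex lies in some ball $B_x$. For each vertex $v$ choose a group $f(v)\in\sigma(v)$. By (\ref{semicontinuous}) and (\ref{inside}), this defines a simplicial map $f:Y\to\cK$ which sends any simplex in $B_x$ to a face of $\sigma(x)$.

\begin{lemma}\label{maps}
\begin{enumerate}
\item[(a)] The map $hf$ is homotopic to the inclusion $Y\hookrightarrow\tM_{<1}$.
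\item[(b)] The set $f(\Omega)$ lies in the skeleton $\cK^{(m-1)}$.
\item[(c)] If $d_\gamma(y)<\eps$ for some hyperbolic $\gamma\in\Gamma$, then $f(y)\in\cK'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $G_\tau$ be the largest group in $f(\tau)$. By (\ref{inside}), both maps are carried by $\tau\mapsto T(G_\tau)$.

(b) If $y\in\Omega$ lies in a simplex contained in $B_x$, then $|D(x)-1|<\eta$. Apply Lemma \ref{short}.

(c) Let $y$ lie in a simplex contained in $B_x$. By (\ref{near}), some $\gamma^j$ with $j\geq1$ has norm $<t$ at $x$. It lies in every $G\in\sigma(x)$ and has $|\gamma^j|<(2J)^{-n}$. By Corollary \ref{stable}(b), $\sigma(x)$ is a simplex of $\cK'$.
\end{proof}

\subsection{Flowing out of the parabolic part}
\begin{proposition}\label{flow}
The inclusion $\tM_{<\eps}\hookrightarrow Y$ is homotopic to a map $\rho$ such that $\rho(y)\in\Omega$ if $D(y)<1$, and $\rho(y)=y$ if $D(y)\geq1$.
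\end{proposition}
\begin{proof}
By (\ref{near}) and (F2), Lemma \ref{central} applies at every point of $R=\{D<2\}$. Take a smooth, locally finite partition of unity $\{\psi_i\}$ on $R$, where $\psi_i$ is supported in an open unit ball about a point $x_i\in R$. Write $\phi_i=\phi_{x_i}$ and $Z_i=Z_{x_i}$. A convex function with no minimum has no critical points, so
$$
\xi:=\sum_i\psi_i\frac{\nabla\phi_i}{|\nabla\phi_i|}
$$
is a smooth vector field on $R$ of length $\leq1$.

\smallskip\noindent{\bf Monotonicity.}
Let $1\neq\gamma\in\Gamma_{x_i}$. The flow of $-\nabla\phi_i$ is $1$-Lipschitz in forward time and commutes with $\gamma$. So it does not increase $d_\gamma$. Consequently it does not increase the distance $D_\gamma$ from the convex set $\{d_\gamma<\eps\}$, when that set is nonempty. Hence
\begin{equation}\label{acute}
\left<\nabla\phi_i,\nabla d_\gamma\right>\geq0,
\end{equation}
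and the same holds for $D_\gamma$ on the set $\{D_\gamma>0\}$, where $D_\gamma$ is $C^1$.

If $\psi_i(y)>0$ and $d_\gamma(y)<5$, then $\gamma\in\Gamma_{x_i}$. Also, $D_\gamma(y)<2$ implies $d_\gamma(y)<5$. It follows that all the functions $\min(d_\gamma,5)$ and $\min(D_\gamma,2)$ are nondecreasing along flow lines of $\xi$. Taking the infimum over parabolic $\gamma$, we see that $D$ is nondecreasing as well.

\smallskip\noindent{\bf Escape.}
We claim that every flow line $y(s)$ starting in $\{D<1\}$ reaches $\{D=1\}$. If it does not, then by completeness it is defined for all $s\geq0$. Let $S$ be the finite set of $\gamma\neq1$ with $d_\gamma(y(0))<5$. If $\psi_i(y(s))>0$, then $d_z(y(s))<3$ for all $z\in Z_i$. By monotonicity, $Z_i\subset S$ and $\phi_i(y(s))\geq\phi_i(y(0))$. In particular, only finitely many different functions $\phi_i$ occur along the flow line. For each of these functions choose a point $y_i$ with $\phi_i(y_i)<\phi_i(y(0))$. Whenever $\psi_i(y(s))>0$, convexity gives
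$$
|\nabla\phi_i(y(s))|\geq\frac{\phi_i(y(0))-\phi_i(y_i)}{d(y_i,y(s))}\geq\frac{a}{1+s},
$$
with $a>0$ independent of $i$ and $s$. The function $F(s)=\sum_{\gamma\in S}\min(d_\gamma(y(s)),5)$ is bounded and Lipschitz. By (\ref{acute}), for almost every $s$,
$$
F'(s)\geq\sum_i\psi_i\Big<\frac{\nabla\phi_i}{|\nabla\phi_i|},\sum_{z\in Z_i}\nabla d_z\Big>=\sum_i\psi_i|\nabla\phi_i|\geq\frac a{1+s}.
$$
This is impossible for a bounded function, which proves the claim.

\smallskip\noindent{\bf Stopping.}
For $D(y)<1$, the times $s\geq0$ at which the flow line from $y$ is in $\Omega$ form a nonempty interval, by the previous two steps. A time that works for $y$ also works on a neighborhood of $y$ in $\{D<1\}$. On the open set $\{D>1-\eta/2\}$ use the time $0$. Averaging these choices with a partition of unity gives a continuous function $\tau\geq0$ on $\tM$. It vanishes on $\{D\geq1\}$, and elsewhere $\tau(y)$ lies in the interval of $y$. Let $\rho(y)$ be the result of flowing $y$ for time $\tau(y)$. Scaling $\tau$ to zero gives the homotopy, during which the points that move stay in $R\subset Y$.
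\end{proof}

\subsection{Assembling the pieces}
\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{flow} and Lemma \ref{maps}(a), the inclusion $\tM_{<\eps}\hookrightarrow\tM_{<1}$ is homotopic to $hf\rho$. A point of $\tM_{<\eps}$ with $D\geq1$ is not in $P$, so it is moved less than $\eps$ by a hyperbolic element. By Lemma \ref{maps}(b) and (c), the map $f\rho$ therefore takes values in
$$
\cK'':=\cK'\cup\cK^{(m-1)}.
$$
Since $h=\beta\alpha$ on $\cK'$, the restriction of $h$ to $\cK''$ factors through the adjunction space $\cN\cup_\alpha\cK''$. This space is obtained from $\cN$ by attaching cells of dimension $\leq m-1$. By Corollary \ref{stable}(a), it is homotopy equivalent to a CW complex of dimension $\leq m-1$.

Finally, suppose only that $-1\leq K\leq0$. Put $\eps_n=\eps\sqrt\eta$ and $C_n=1/\eps$. Given $0<\eps'\leq\eps_n$, multiply all distances by $\eps/\eps'\geq\eta^{-1/2}$. The new metric has $-\eta\leq K\leq0$. Its $\eps$-thin and $1$-thin parts are the $\eps'$-thin and $C_n\eps'$-thin parts of the old one.
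\end{proof}

\section{Finite volume manifolds (Proofs of Theorem \ref{tame} and Corollary \ref{group})}\label{ends}
Suppose $M$ has finite volume. An embedded ball has at least the Euclidean volume, so the image of $\tM\setminus\tM_{<\eps}$ in $M$ is compact for every $\eps$. Conversely, every compact subset of $M$ lies in this image when $\eps$ is small.

\begin{proof}[Proof of Theorem \ref{tame}]
Choose a product neighborhood $\partial M\times[0,\infty)$ of infinity. For small $\eps$ and then large $s$,
$$
\partial\tM\times[s,\infty)\subset\tM_{<\eps}\subset\tM_{<C_n\eps}\subset\partial\tM\times[0,\infty).
$$
The composite inclusion is a homotopy equivalence. By Theorem \ref{main}, $\partial\tM$ is a homotopy retract of a complex of dimension $\leq m-1$. This gives the first two equalities in (\ref{vanishing}). The third follows by taking group ring coefficients on each component.

If $m=1$, the components of $\partial\tM$ are contractible. If $m=2$, they are aspherical and their fundamental groups embed in free groups, so they are homotopy equivalent to graphs. This also proves Corollary \ref{free}. For $m\geq3$ we use Wall's theorem \cite[Theorem E]{wall}: a connected complex $X$ with $H_i(\widetilde X)=0$ for $i>k$, and $H^{k+1}(X;V)=0$ for all local systems $V$, is homotopy equivalent to a complex of dimension $\leq\max(k,3)$. Apply it to each component with $k=m-1$.
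\end{proof}

\begin{proof}[Proof of Corollary \ref{group}]
Exhaust $M$ by compact codimension zero submanifolds $M_i$, and let $E_i\subset\tM$ be the preimage of $M\setminus\mathrm{int}\,M_i$. Write $F=\Z\Gamma\otimes B$ with $B$ free abelian. If $k<n/2$, then $n-k-1\geq m\geq1$. Twisting by the orientation character does not change the isomorphism type of $F$. So Lefschetz duality, excision and the contractibility of $\tM$ give isomorphisms
$$
H^k(M_i;F)\cong H_{n-k}(\tM,E_i;B)\cong H_{n-k-1}(E_i;B),
$$
which are natural in $i$. For each $i$ there are $\eps\leq\eps_n$ and $j>i$ with $E_j\subset\tM_{<\eps}\subset\tM_{<C_n\eps}\subset E_i$. By Theorem \ref{main}, the restriction $H^k(M_j;F)\to H^k(M_i;F)$ is zero. So both $\lim$ and $\lim^1$ of this tower vanish for every $k<n/2$. Milnor's exact sequence gives $H^k(\Gamma;F)=H^k(M;F)=0$.

A group of finite cohomological dimension $k$ has $H^k(\Gamma;F)\neq0$ for some free module $F$ \cite[VIII.2.3]{brown}, so the cohomological dimension is $\geq n/2$. The last assertion follows as in \cite{avramidi}. If $\Gamma$ were a nontrivial free product, both factors would be infinite, and the Mayer--Vietoris sequence would embed $\Z\Gamma$ in $H^1(\Gamma;\Z\Gamma)$. This group is zero when $n\geq3$.
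\end{proof}

\section{Questions}\label{questions}
\subsection{Dimensions six and seven}
In these dimensions Theorem \ref{tame} makes $\partial\tM$ a homotopy retract of a $2$-complex. We have not shown that it is homotopy equivalent to one, because Wall's theorem does not reach dimension two.
\begin{question}
If $M$ is tame, has finite volume, and $n=6$ or $7$, is $\partial\tM$ homotopy equivalent to a $2$-complex?
\end{question}

\subsection{The constant}
Corollary \ref{atmostn} and Lemma \ref{local} are proved by compactness, so the argument gives no value for $C_n$.
\begin{question}
How fast must $C_n$ grow with $n$?
\end{question}

\end{document}
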